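\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\eu}{eu}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\rH}{\mathrm H}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{pg}[theorem]{}

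\title[Primes in the Brauer--Manin obstruction]{Degenerations of K3 surfaces and boundedness of\\ the primes in the Brauer--Manin obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that only finitely many primes take part in the Brauer--Manin obstruction to the Hasse principle on K3 surfaces of given degree over number fields of given degree. For each $d$ there is a constant $c$ such that, on every K3 surface of degree $2d$ over a number field $k$, the obstruction is completely captured by the classes whose order has no prime factor larger than $c^{[k:\Q]}$. The result is unconditional and holds in every Picard rank.

The proof is local. We compute the evaluation maps of Brauer classes on Kulikov models, and we deduce that a $p$-adic point can be moved so that it agrees with the zero-cycle $c_2/24$ on $\ell$-primary classes for all large $\ell$, without changing its values for small $\ell$.
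\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The primes that obstruct the Hasse principle}

Let $X$ be a K3 surface over a number field $k$. Every subgroup $B\subset\Br(X)$ cuts out a set of adelic points $X(\A_k)^B$ containing $X(k)$, and Skorobogatov \cite{Sko09} has conjectured that $X$ has a rational point as soon as $X(\A_k)^{\Br(X)}$ is nonempty. The group $\Br(X)$ is finite modulo constants \cite{SZ08}, but no uniform bound on the primes dividing the order of this quotient is known, even for quartic surfaces over $\Q$.

One may still hope to say in advance which primes are able to produce an obstruction. Versions of this question were raised by Ieronymou and Skorobogatov \cite{IS15}, by Creutz and Viray \cite{CV18}, and by Viray \cite{Vir23}. The prime $2$ does not suffice, and neither do the primes dividing the degree. As far as we know, it has remained open whether finitely many primes suffice once the degree and the ground field are fixed. We show that they do.

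A K3 surface has \emph{degree $2d$} if it carries an ample line bundle $H$ with $H^2=2d$. For a torsion abelian group $A$ we write $A=A_{\le N}\oplus A_{>N}$, where $A_{\le N}$ is the sum of the $\ell$-primary parts for the primes $\ell\le N$.

\begin{theorem}\label{thm:main}
For every positive integer $d$ there is a constant $c=c(d)$ with the following property. Let $X$ be a K3 surface of degree $2d$ over a number field $k$, and let $N\ge c^{[k:\Q]}$. Then for every subgroup $B\subset \Br(X)$,
\[
 X(\A_k)^{B}=\emptyset\quad\Longleftrightarrow\quad X(\A_k)^{B_{\le N}}=\emptyset .
\]
\end{theorem}

In the terminology of \cite{Vir23}, the group $\Br(X)_{\le N}$ \emph{completely captures} the obstruction. Here is a special case.

\begin{corollary}
There is an absolute constant $N$ such that, for every smooth quartic surface $X$ over $\Q$, the group $\Br(X)_{>N}$ does not obstruct the Hasse principle, and $\Br(X)$ obstructs it only if $\Br(X)_{\le N}$ does.
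\end{corollary}

Earlier results in this direction are of three kinds.
\begin{enumerate}[leftmargin=*]
\item Classes of odd order do not obstruct the Hasse principle on diagonal quartics over $\Q$ \cite{IS15} or on Kummer surfaces \cite{SZ17}. On the latter the $2$-primary part captures the obstruction, by Skorobogatov's appendix to \cite{CV18}.
\item Classes of order $3$ can obstruct on K3 surfaces of degree $2$. Corn and Nakahara \cite{CN18} found an algebraic example, and Berg and V\'arilly-Alvarado \cite{BVA20} a transcendental one.
\item The finiteness in Theorem~\ref{thm:main} would follow from the conjectured uniform boundedness of Brauer groups of K3 surfaces \cite{VA17,OSZ21}. That conjecture is known for surfaces with complex multiplication \cite{OS18}. Its $\ell$-primary version is known in one-parameter families, for one prime $\ell$ at a time \cite{CC20}.
\end{enumerate}
Theorem~\ref{thm:main} applies to the whole $19$-dimensional moduli space and to all large primes at once.

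\begin{remark}
We do not bound the Brauer group itself. We also do not compute $c(d)$ or remove the dependence on $d$ and $[k:\Q]$. In particular, we do not decide the sharper question in \cite{Vir23}, whether the primes $2$ and $3$ always suffice.
\end{remark}

\subsection{Moving local points}

On a Kummer surface one can multiply a local point by an integer, and so kill the contribution of some primes while keeping that of the others \cite{SZ17,CV18}. A general K3 surface has no such operation. It does have a natural origin, the Beauville--Voisin class $c_2(X)/24$ \cite{BV04}. Theorem~\ref{thm:main} follows from the next result, which says that the effect of multiplication can still be achieved.

\begin{theorem}[$=$ Theorems~\ref{thm:large} and~\ref{thm:small}]\label{thm:local}
For every $d$ there is a constant $C=C(d)\ge 11$ with the following property. Let $X$ be a K3 surface of degree $2d$ over a $p$-adic field $F$ with absolute ramification index $e(F)$ and residue field of order $q$. Assume that
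\begin{enumerate}[leftmargin=*]
\item $p>C\,e(F)$ and $N\ge C$, or
\item $N\ge q^{C}$.
\end{enumerate}
Then for every $x\in X(F)$ there is a point $x'\in X(F)$ such that
\begin{equation}\label{eq:goal}
 \alpha(x')=\alpha(x)\ \text{ for }\alpha\in\Br(X)_{\le N},\qquad
 24\,\alpha(x')=\alpha(c_2(X))\ \text{ for }\alpha\in\Br(X)_{>N}.
\end{equation}
\end{theorem}

In case (2) a computation in Galois cohomology shows that $x'=x$ works. Case (1) takes up most of the paper, since there classes of arbitrarily large order can have nonconstant evaluation maps. We show that on a maximally degenerate model such a class is, in every toric chart, a single symbol $(u,w)_\zeta$ plus a constant. Any further term would lift a map of degree $24$ from the sphere to the $j$-line to the modular curve $X_1(\ell)$, which is impossible for $\ell\ge11$. We identify the constant by localizing $c_2$. A point at which the class takes any other value must specialize to a torus, or, for the other degeneration type, to a $\G_m$-torsor over an elliptic curve. There Lang's theorem lets us move it.

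The use of residues to evaluate Brauer classes follows Colliot-Th\'el\`ene and Skorobogatov \cite{CTS13} and Bright \cite{Bri15}. Esnault and Wittenberg \cite{EW16} used the combinatorics of Kulikov models to study zero-cycles over $\mathbb C((t))$, where the symbols above play no role. The symbol $\{u,w\}$ on a degenerating K3 surface appears in work of Kontsevich and Soibelman \cite{KS06}. Our treatment of $p$-primary classes extends to Kulikov models a result of Bright and Newton \cite{BN23} for good reduction.

\subsection{Notation}

Throughout, $F$ is a finite extension of $\Q_p$ with ring of integers $\cO$, uniformizer $\pi$ and residue field $\F$. For a Brauer class $\alpha$ and a zero-cycle $z$ we write $\alpha(z)\in\Br(F)=\Q/\Z$ for the evaluation. We abbreviate $\rH^1(V,\Q/\Z)$ to $\rH^1(V)$, and identify $\rH^1(\F)$ with $\Br(F)$. A character $\chi\in\rH^1(V)$ of an $\F$-variety can be evaluated on zero-cycles; it is \emph{constant} if it comes from $\rH^1(\F)$. We write $(\chi,f)$ and $(f,g)_\zeta$ for cyclic algebras, where $\zeta$ is a root of unity. The word \emph{bounded} means bounded in terms of $d$ alone.

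\section{Models of K3 Surfaces over $p$-adic Fields}

In this section we recall the structure of Kulikov models, and construct models that carry a Galois action.

\subsection{Kulikov models}

\begin{definition}[Kulikov models]
A \emph{Kulikov model} of a K3 surface $X/F$ is a regular algebraic space $\cX$, proper and flat over $\cO$, with generic fiber $X$ and trivial dualizing sheaf, whose special fiber $Y$ is a reduced strict normal crossings divisor. It is \emph{split} if all strata of $Y$ are geometrically irreducible and Galois acts trivially on the geometric N\'eron--Severi group of every component.
\end{definition}

The \emph{boundary} of a component $V$ of $Y$ is the union of its double curves. It is an anticanonical divisor, and we denote its complement by $V^\circ$. Geometrically, $Y$ is of one of three types \cite{Nak00,CL16}.
\begin{enumerate}[(I),leftmargin=*]
\item $Y$ is a smooth K3 surface.
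\item $Y$ is a chain $V_0,\dots,V_r$. The ends are rational, the other components are ruled over an elliptic curve, and the double curves $E_i=V_{i-1}\cap V_i$ are elliptic and are sections of the rulings.
\item The components are rational, their boundaries are cycles of rational curves, and the dual complex is a triangulated sphere.
\end{enumerate}
The Euler characteristics $\eu(V^\circ)$ are nonnegative, and their sum is $\eu(X)=24$. We write $\Omega$ for the bundle of relative logarithmic $1$-forms on $\cX$. Its restriction to $V$ is the bundle of $1$-forms with logarithmic poles along the boundary.

A \emph{corner} is a node of the boundary. A \emph{corner blow-up} of $V$ is obtained by repeatedly blowing up corners and adding the exceptional curves to the boundary; we allow $V$ itself. An \emph{exceptional chain} on such a surface is a chain of smooth rational curves, none in the boundary, of which the first is a $(-1)$-curve and the others are $(-2)$-curves. By adjunction it meets the boundary once, transversally. If the model is split, all curves in the chain are defined over $\F$.

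In type III, some corner blow-up of $V$ has a \emph{toric model}, that is, a contraction of disjoint exceptional chains onto a smooth toric surface with its toric boundary \cite[Proposition~1.3]{GHK15}. The proof of this fact is valid in every characteristic. The number of contracted curves is $\eu(V^\circ)$.

\begin{pg}[Base change]\label{pg:bc}
Let $\cX$ be split and let $F_1/F$ be a finite extension with ramification index $r$. The base change of $\cX$ is log smooth, and its dual complex is that of $\cX$ dilated by $r$. Any subdivision into unimodular simplices gives a split Kulikov model over $F_1$. The old components undergo corner blow-ups, and the new ones are toric or minimal ruled. If $F_1=F(\pi^{1/r})$ with $r$ a large power of $2$, the subdivision can be made to contain edges in any prescribed finite set of rational directions at the old vertices. So in type III we can arrange that every component has a toric model.
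\end{pg}

\subsection{Equivariant models}

For $p$ large relative to $d$, Kulikov models exist after a finite extension by work of Maulik \cite{Mau14} and Matsumoto \cite{Mat15}. We need a version that keeps track of the Galois group. The use of toroidalization to obtain uniformity in $p$ is due to Denef \cite{Den16}.

\begin{theorem}\label{thm:model}
There is a constant $C_1=C_1(d)$ with the following property. Let $p>C_1$, let $X/F$ be a K3 surface of degree $2d$, and let $x\in X(F)$. There are a Galois extension $F'/F$ with group $G$ of order at most $C_1$, and a normal projective model $\cW$ of $X_{F'}$ to which the action of $G$ extends, such that:
\begin{enumerate}[leftmargin=*]
\item the special fiber $W$ is reduced, and $K_{\cW}\sim0$;
\item $\cW$ is log smooth near the non-normal locus of $W$, and elsewhere $W$ has only rational double points;
\item subdividing along the non-normal locus and resolving the rational double points simultaneously gives a split Kulikov model $\cX\to\cW$;
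\item $x$ specializes to a normal point of $W$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: a log smooth model.}
The surfaces in question are embedded by $3H$, so they are fibers of one family over a $\Q$-scheme of finite type. By Noetherian induction it suffices to treat the fibers over a dense open subset of an integral base $S$. Compactify the family and apply weak toroidalization \cite[Theorem~1.1]{ADK13}. After birational modifications of source and target, it becomes a projective log smooth morphism between smooth proper varieties with strict normal crossings boundaries. Shrinking $S$, we may assume that it lies in the interior of the new base, and that the new fibers over $S$ are smooth and birational to the old ones. Spread this morphism out over $\Z[1/C_1!]$, together with a relatively ample line bundle $L$.

A point of $S(F)$ extends to a morphism of log schemes from $\Spec\cO$ to the proper base. Let $\cX_0$ be the fine and saturated pullback. It is log smooth over $\cO$, hence normal and flat. It is finite over the ordinary pullback, so $L$ is ample on it. Computing $L^2$ on the special fiber shows that the number of geometric components and their multiplicities are bounded. After a projective simplicial subdivision without new rays, $\cX_0$ is $\Q$-factorial. If $Y_0$ is its reduced special fiber, then $(\cX_0,Y_0)$ is log canonical and its log canonical centers are the strata of $Y_0$.

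\emph{Step 2: a minimal model.}
The pair $(\cX_0,Y_0-\epsilon\operatorname{div}\pi)$ is klt for small $\epsilon>0$. As $p>5$, its minimal model program over $\cO$ exists and terminates \cite{BMP23}. It is also a $(K+Y_0)$-minimal model program. It ends with a $\Q$-factorial log canonical pair $(\cX_1,Y_1)$ with generic fiber $X$ and with $K_{\cX_1}+Y_1$ nef. Discrepancies increase strictly over the locus that is modified. Hence $\cX_1$ agrees with $\cX_0$ near the generic point of each log canonical center of $(\cX_1,Y_1)$.

\emph{Step 3: base change.}
Let $m$ be the least common multiple of the multiplicities. Let $F'$ be a Galois extension of degree prime to $p$ containing $\pi^{1/m}$, with integers $\cO'$ and uniformizer $\pi'$. Let $\cW$ be the normalization of $\cX_1\otimes\cO'$. By Abhyankar's lemma $W$ is reduced, and $K_\cW+W$ is the pullback of $K_{\cX_1}+Y_1$. This divisor is nef and linearly equivalent to a vertical divisor, which must then be a multiple of $W$. This proves (1).

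The pair $(\cW,W)$ is log canonical, and its log canonical centers lie over those of $(\cX_1,Y_1)$ \cite[2.42--2.43]{Kol13}. So $\cW$ is log smooth at their generic points. Moreover $\cW$ is klt, hence Cohen--Macaulay because $p>5$ \cite[Theorems~3 and~19]{BK23}. Thus $W$ is Gorenstein. Away from the centers of dimension at most one, $W$ is normal and klt by adjunction, so it has rational double points.

It remains to consider a closed point that lies on a one-dimensional center and is not itself a center. There the normalization of $W$, with its conductor, is a plt pair whose log canonical divisor is Cartier. So it consists of smooth surfaces with smooth curves on them. The two sheets along a double curve lie over different components of $Y_1$. Since $W$ is $S_2$, it follows that $W$ is locally $st=0$ \cite[5.3]{Kol13}. Hence $\cW$ is formally $st=g(z)$ with $g$ divisible by $\pi'$. Both branches of $W$ are $\Q$-Cartier, which forces $g$ to be a unit times a power of $\pi'$. This proves (2).

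\emph{Step 4: resolution.}
After a finite extension the rational double points have a simultaneous resolution \cite{Art74}, and a unimodular subdivision then gives a Kulikov model. We check that an extension of bounded degree suffices and makes the model split.

Because $\sum\eu(V^\circ)=24$, the number and the types of the rational double points are bounded. For large $p$, the cover of the deformation space over which such a point can be resolved has degree equal to the order of the Weyl group \cite{Art74,SB01}. Next, the dual complex of $W$ is a point, an interval, or a sphere divided into polygons. It has boundedly many vertices, hence boundedly many cells. So a bounded unramified extension makes all strata geometrically irreducible. Finally, the quotient of $\NS(V_{\overline\F})$ by the boundary classes has rank at most $\eu(V^\circ)+1$, so Frobenius then acts on $\NS(V_{\overline\F})$ with bounded order. Passing to a Galois closure and using \ref{pg:bc}, we obtain (3).

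If $x$ specializes to the non-normal locus, it determines a $G$-invariant integral point of the dual complex. The star subdivision at this point preserves (1)--(3) and achieves (4).
\end{proof}

\section{Brauer Classes on Kulikov Models}\label{sec:kulikov}

In this section $\cX$ is a split Kulikov model of $X/F$, and $j\colon X\to\cX$ is the inclusion. We determine the residues of tame Brauer classes along the components of $Y$.

\subsection{Tame classes}

For a closed point $y\in Y$ put $A_y=\cO^{\mathrm h}_{\cX,y}[1/\pi]$, and let $t_i$ be local equations of the components through $y$.

\begin{definition}[Tame classes]
A class $\alpha\in\Br(X)$ is \emph{tame} if, for every $y$, its image in $\Br(A_y)$ is a sum of classes $(\psi,t_i)$ with $\psi$ unramified and classes $(t_i,t_{i'})_\zeta$ with $\zeta$ of order prime to $p$. It is \emph{normalized} if $\alpha(c_2(X))=0$.
\end{definition}

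Classes of order prime to $p$ are tame, by absolute purity \cite{Fuj02}. Over the henselization at the generic point of a component $V$, a tame class decomposes uniquely as
\[
 \alpha=\alpha_V+(\chi_V,\pi),\qquad \alpha_V\in\Br(V^\circ),\quad\chi_V\in\rH^1(V^\circ).
\]
We will use three properties of this decomposition.
\begin{enumerate}[(T1),leftmargin=*]
\item If $x\in X(F)$ specializes to $\bar x\in V^\circ$, then $\alpha(x)=\chi_V(\bar x)$.
\item Along a double curve $D\subset V\cap V'$, the character $\chi_V$ is tamely ramified. It is unramified if and only if $\chi_{V'}$ is, and then the residue of $\alpha_V$ is $\partial_D\alpha_V=(\chi_{V'}-\chi_V)|_D$.
\item Let $R$ be a complete integral curve on a corner blow-up of $V$, not in the boundary and avoiding the corners. Then $\sum_D(\partial_D\alpha_V)(R\cdot D)=0$, the sum being over the boundary components.
\end{enumerate}
The first two are read off from the local form of $\alpha$. The third is the reciprocity law for the restriction of $\alpha_V$ to the global field $\F(R)$.

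\begin{theorem}\label{thm:residues}
Let $\alpha$ be a tame normalized class whose order $n$ is a power of a prime $\ell\ge11$, and let $V$ be a component of $Y$.
\begin{enumerate}[(a),leftmargin=*]
\item If $\chi_V$ is constant, then $\chi_V=0$.
\item If $\chi_V$ is unramified along a boundary component $D$ of a corner blow-up of $V$, then $\chi_V|_D$ is an integer multiple of $\partial_D\alpha_V$.
\item If $\chi_V\neq0$, then either $Y$ has type III and $\ell\ne p$, or $Y$ has type II, $V$ is not an end of the chain, and $\chi_V$ is pulled back from the base of the ruling.
\end{enumerate}
\end{theorem}

Before the proof we record a consequence of (b).

\begin{lemma}\label{lem:chain}
Let $\alpha$ be a tame class satisfying \textup{(b)}, and let $Z$ be an exceptional chain meeting the boundary at $z\in D$. Then $\chi_V$ is unramified along $D$, we have $(\partial_D\alpha_V)(z)=0$, and $\chi_V|_Z=0$.
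\end{lemma}

\begin{proof}
Let $R\subset Z$ be the $(-1)$-curve. Since $R\setminus\{z\}\simeq\A^1$ has no nontrivial tame geometric covers, $\chi_V$ is unramified along $D$. By (T3) we have $(\partial_D\alpha_V)(z)=0$, so $\chi_V(z)=0$ by (b). Finally, $z$ is a rational point and $Z$ is geometrically simply connected.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:residues} in types I and II}

In type I the character $\chi_Y$ is a constant $c$, because $Y$ is geometrically simply connected. Then $\alpha-c$ vanishes on all closed points of $X$. So $24c=0$, and $c=0$.

In type II, the rational surface $V_0$ contains a rational curve $R_0$ with $R_0\cdot E_1\in\{1,2,3\}$. Hence $E_1$ is not divisible by $\ell$ in the geometric Picard group. So $\chi_{V_0}$ is unramified along $E_1$, and is therefore a constant $c$. A tame character of $V_i^\circ$ that is unramified along $E_i$ is also unramified along $E_{i+1}$, as one sees on a fiber. By (T2) and induction, every $\chi_i:=\chi_{V_i}$ is unramified on $V_i$.

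Identify the double curves with a single curve $E$ by means of the rulings, and view each $\chi_i$ in $\rH^1(E)$. By (T3) for the smooth fibers, $\chi_{i+1}-2\chi_i+\chi_{i-1}$ vanishes at almost all closed points of $E$. By Chebotarev's theorem it is zero. Thus
\[
 \chi_i=c+is,\qquad \partial_{E_{i+1}}\alpha_{V_i}=s,\qquad\partial_{E_i}\alpha_{V_i}=-s
\]
for some $s\in\rH^1(E)$. By (T3) we have $s(R_0\cdot E_1)=0$. So a multiple of $s$ that is constant is zero, and in particular $\chi_r=c$. Every singular fiber of a ruling contains a $(-1)$-curve, and (T3) for this curve shows that $s$ vanishes at the corresponding point of $E$.

It remains to show that $c=0$. For every $1$-cycle $z$ on $\cX$ we have
\[
 \alpha(z_F)=\sum\nolimits_i\chi_i(z\cdot V_i).
\]
For horizontal cycles this follows from the local form of $\alpha$. For vertical cycles, which may be moved off the double curves, it is (T3). Apply the formula to $c_2(\Omega)$. For $0<i<r$, the pullback of a nonzero $1$-form on $E$ is a section of $\Omega|_{V_i}$ whose zeros lie in the singular fibers. Hence $\chi_i-c$ vanishes on $c_2(\Omega|_{V_i})$ for every $i$. We conclude that $0=\alpha(c_2(X))=24c$. \qed

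\subsection{Proof of Theorem~\ref{thm:residues} in type III}

Adjoining $\pi^{1/r}$, with $r$ a power of $2$, multiplies $\chi_V$ by $r$ and does not change $\alpha_V$. By \ref{pg:bc} we may therefore assume that every component has a toric model. We use the notation of Appendix~\ref{app}: $Z_V\subset V$ is the contracted locus, $\T_V=V^\circ\setminus Z_V$ is a split torus with character lattice $M_V$, and these lattices form a local system $M$.

\emph{Step 1: a normal form.}
Let $u,w$ be a basis of $M_V$. At a corner $y$ of $V$, lift $u$ and $w$ to units of $A_y$. We claim that there are a root of unity $\zeta\in F$ of order prime to $p$, tame characters $\psi_1,\psi_2\in\rH^1(F)$, and a class $c\in\Br(F)$, all of $\ell$-power order, such that
\begin{equation}\label{eq:normal}
 \alpha=(u,w)_\zeta+(\psi_1,u)+(\psi_2,w)+c\quad\text{in }\Br(A_y)
\end{equation}
for every corner $y$ of $V$. By (T2), a tame class in $\Br(A_y)$ is determined by $\chi_V$ and the two residues of $\alpha_V$. So it suffices to match these data, and for given $u,w$ the coefficients are determined by any one corner.

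Suppose that $\ell\ne p$. The cohomology of $\T_V$ is generated by constants and the classes of $u$ and $w$. We can then match $\chi_V$ using $c$ and the ramified parts of the $\psi_i$, and match $\alpha_V$ using $\zeta$ and the unramified parts.

Suppose that $\ell=p$. Then every $\chi_V$ is unramified on the rational surface $V$, hence constant, and so are the residues $\partial_D\alpha_V$. By (T3), the divisor $\sum(\partial_D\alpha_V)D$ with coefficients in $\Q/\Z$ is numerically trivial on the toric model. The Picard lattice is unimodular, so this is the divisor of an element of $M_V\otimes\Q/\Z$. This gives \eqref{eq:normal} with $\zeta=1$.

\emph{Step 2: removing the linear terms.}
Changing the basis $u,w$, or scaling it by elements of $F^\times$, replaces $\zeta$ by $\zeta^{\pm1}$. Since $Y$ is connected, the order $n'$ of $\zeta$ is independent of $V$. Apply \eqref{eq:normal} to $n'\alpha$, which has no symbol term. The uniqueness of the coefficients shows that the elements
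\[
 u\otimes n'\psi_1+w\otimes n'\psi_2\in M_V\otimes\rH^1(F)
\]
agree at the triple points. They form a global section of $M\otimes\rH^1(F)$ of $\ell$-power order, so they vanish by Lemma~\ref{lem:monodromy}.

Thus $\psi_1$ and $\psi_2$ are Kummer characters of exponent $n'$, and we can absorb them into the symbol:
\[
 \alpha=(au,bw)_\zeta+c_V,\qquad a,b\in F^\times.
\]
At a triple point, uniqueness of the coefficients determines $au$ and $bw$ up to $n'$-th powers once the basis is fixed. Hence $c_V=c$ is independent of $V$.

Put $\beta=\alpha-c$. Write $au=\pi^{i}u_0$ and $bw=\pi^{i'}w_0$, where $u_0$ and $w_0$ are unit multiples of $u$ and $w$. Let $\kappa$ denote the Kummer character attached to $\zeta$. As $n'$ is odd, the data attached to $\beta$ are
\[
 \beta_V=(u_0,w_0)_\zeta,\qquad \chi_V(\beta)=\kappa\bigl(u_0^{\,i'}w_0^{-i}\bigr).
\]
The second is constant only if $i\equiv i'\equiv0\pmod{n'}$, and then it is zero. For (b), choose the basis so that $u$ has order $0$ and $w$ has order $1$ along $D$. If $\chi_V(\beta)$ is unramified along $D$, then $i\equiv0$, and $\chi_V(\beta)|_D=i'\kappa(u_0)=i'\partial_D\beta_V$. If $\ell=p$, then $n'=1$. So $\beta$ satisfies (a)--(c).

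\emph{Step 3: the constant.}
It remains to show that $\beta(c_2(X))=0$, for then $24c=0$ and $\alpha=\beta$. If $\ell=p$, then $\beta$ has no residues and vanishes on all closed points. So assume that $\ell\ne p$. Lift $\beta$ to
\[
 \tilde\beta\in\rH^2(X,\mu_n)=\rH^2(Y,Rj_*\mu_n).
\]
The value $\beta(c_2(X))$ is the product $c_2(\Omega|_Y)\cup\tilde\beta$ in $\rH^6(X,\mu_n^{\otimes3})=\Z/n$.

Let $Z=\bigcup Z_V$. By Lemma~\ref{lem:chain} and (T2), the image of $\tilde\beta$ in $\rH^0(Z,R^2j_*\mu_n)$ is zero. For the same reason, so is the resulting class $(\chi_V(\beta)|_{Z\cap V})_V$ in $\rH^1(Z,R^1j_*\mu_n)$. Hence $\tilde\beta|_Z$ comes from $\rH^2(Z,\mu_n)$. By Lemma~\ref{lem:c2}, the class $c_2(\Omega|_Y)$ comes from $\rH^4_Z(Y,\mu_n^{\otimes2})$. The product therefore comes from $\rH^6_Z(Y,\mu_n^{\otimes3})$, by way of $\rH^6(Y,\mu_n^{\otimes3})$. This last group is zero, because $Y$ is a surface over a finite field. \qed

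\section{Classes of $p$-power Order}

In this section we show that the results of \S\ref{sec:kulikov} apply to all Brauer classes when $F$ is not too ramified.

\begin{proposition}\label{prop:wild}
Let $\cX$ be a split Kulikov model of $X/F$. If $p\ge11$ and $e(F)<p-1$, then every class in $\Br(X)$ is tame.
\end{proposition}

Let $F_1=F(\mu_p)$, with uniformizer $\pi_1$, and let $\cX_1$ be a Kulikov model over $F_1$ obtained as in \ref{pg:bc}. Let $Y_1$ be its special fiber and $\omega^\bullet$ the logarithmic de Rham complex of $Y_1$, with cycles $\mathcal Z^\bullet$ and boundaries $\mathcal B^\bullet$. Put $e'=p\,e(F_1)/(p-1)$, which is a multiple of $p$.

We recall the theorem of Bloch--Kato and Hyodo \cite{BK86,Hyo88}; see \cite[Theorem~3.3.7]{Sat07}. It is \'etale local, so it applies to algebraic spaces. The sheaf $U^0=R^2j_*\mu_p^{\otimes2}|_{Y_1}$ is filtered by the subsheaves $U^m$ generated by symbols $\{1+\pi_1^mf,g\}$, with $f$ regular and $g$ invertible on the generic fiber. One has $U^{e'}=0$, and there are exact sequences
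\begin{align*}
 &0\to\omega^1_{\log}\to U^0/U^1\to\omega^2_{\log}\to0,\\
 &0\to\mathcal B^1\to U^m/U^{m+1}\to\omega^1/\mathcal B^1\to0&&(0<m<e',\ p\nmid m),\\
 &0\to\mathcal B^1\to U^m/U^{m+1}\to\omega^1/\mathcal Z^1\to0&&(0<m<e',\ p\mid m).
\end{align*}
For $m>0$ the symbol above maps to $f\dlog g$. If $p\nmid m$, the stalk of $U^m/U^{m+1}$ at a generic point is isomorphic to the module of $1$-forms. This isomorphism sends $\{1+\pi_1^mf,\pi_1^ag\}$, with $g$ a unit, to $f\dlog g\pm(a/m)\,df$.

\begin{proof}[Proof of Proposition~\ref{prop:wild}]
Let $\alpha$ have $p$-power order. We first show that its image in $\rH^0(Y_1,R^2j_*\G_m)$ is zero. If not, replace $\alpha$ by a multiple whose image has order $p$. Tensoring with a generator of $\mu_p$ gives a nonzero global section $s$ of $U^0$. Let $m<e'$ be maximal such that $s$ lies in $U^m$.

By Lemma~\ref{lem:forms} the sheaf $\omega^1$ has no nonzero global section. The same then holds for $\omega^1_{\log}$ and $\mathcal B^1$, and for $\mathcal Z^1/\mathcal B^1$ by the Cartier isomorphism. Hence $s$ has a nonzero image $\eta$ under the map $U^m/U^{m+1}\to\omega^2$, which for $m>0$ is induced by $d$. As $\omega^2$ is trivial, $\eta$ vanishes nowhere.

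Suppose that $p\nmid m$. On every component, $s$ defines a rational $1$-form whose differential is $\eta$. This form has at most logarithmic poles along the boundary and no other poles, because $s$ is locally a sum of symbols everywhere. This contradicts the second assertion of Lemma~\ref{lem:forms}.

So $p\mid m$. Let $\sigma$ generate the inertia group of $F_1/F$, which has order $r\mid p-1$, and write $\sigma\pi_1/\pi_1\equiv\theta\in\F_p^\times$. At the generic point of a component coming from $\cX$, the automorphism $\sigma$ acts trivially on the residue field, so it multiplies $\eta$ by $\theta^m$. On the other hand it fixes $\alpha$, and it acts on $\mu_p$ by $\theta^{e(F_1)/(p-1)}=\theta^{e'}$. Thus the positive integer $e'-m$ is divisible by both $r$ and $p$. This gives $e'\ge pr$, that is, $e(F)\ge p-1$, contrary to our hypothesis.

We have shown that $\alpha_{F_1}$ vanishes \'etale locally on $\cX_1$, so it is tame. Since $[F_1:F]$ is prime to $p$, the class $\alpha$ is split by an unramified extension at the generic point of each component $V$ of $Y$. Its residue $\chi_V$ is unramified on all of $V$, because this holds over $F_1$. At a closed point $y$, the class $\alpha-\sum(\chi_{V_i}(y),t_i)$ is then unramified in codimension one on $\Spec\cO^{\mathrm h}_{\cX,y}$. It vanishes by purity for the Brauer group \cite{Ces19}.
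\end{proof}

\section{Large Residue Characteristic}

In this section we prove the first case of Theorem~\ref{thm:local}.

\begin{theorem}\label{thm:large}
There is a constant $C=C(d)$ such that the following holds. If $X/F$ has degree $2d$, $p>C\,e(F)$ and $N\ge C$, then for every $x\in X(F)$ some $x'\in X(F)$ satisfies \eqref{eq:goal}.
\end{theorem}

Take $C>\max(C_1+1,11)$; we will enlarge it once more. Choose $F'$, $G$ and $\cX\to\cW$ as in Theorem~\ref{thm:model}, and let $\F'$ be the residue field of $F'$. By Proposition~\ref{prop:wild}, all Brauer classes are tame on $\cX$. Let $\bar x\in W$ be the specialization of $x$, and let $U$ be the connected component of the normal locus of $W$ containing it. The group $G$ acts on $U$ and fixes $\bar x$. The minimal resolution of $U$ is $V^\circ$ for a component $V$ of the special fiber of $\cX$, and $x$ specializes to a point $\tilde x\in V^\circ$.

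Every class in $\Br(X)_{>N}$ is a normalized class plus a constant. If all normalized classes in $\Br(X)_{>N}$ vanish at $x$, we take $x'=x$. Otherwise, fix one such class $\alpha$, of order a power of a prime $\ell>N$, with $\alpha(x)\ne0$. Let $\chi$ and $\alpha_V$ be the data attached to $\alpha_{F'}$ along $V$. Then $\chi$ is $G$-invariant and $\chi(\tilde x)\ne0$. By Theorem~\ref{thm:residues}, $\chi$ is nonconstant and we are in one of the two cases of part (c). By Lemma~\ref{lem:chain}, the point $\tilde x$ lies on no exceptional chain.

\subsection{An invariant chart}

\begin{lemma}\label{lem:swap}
Suppose that a corner blow-up of $V$ has a ruling with two boundary sections $S_+,S_-$, along which $\chi$ is unramified. Then no element of $G$ preserves the ruling and exchanges $S_+$ and $S_-$.
\end{lemma}

\begin{proof}
View $\chi$ and $s_\pm=\partial_{S_\pm}\alpha_V$ as characters of the function field of the base. Property (T3) for the fibers gives $s_-=-s_+$, and Theorem~\ref{thm:residues}(b) gives $\chi=as_+$ for an integer $a$. An element $g\in G$ changes $\alpha_V$ by a class $(\chi,\lambda)$ with $\lambda\in\F'^\times$, and this class has no residue along $S_\pm$. If $g$ exchanged the sections, we would get $g^*s_+=s_-$. Then $\chi=g^*\chi=-\chi$, which is impossible as $\chi$ is nonzero of odd order.
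\end{proof}

\begin{lemma}\label{lem:chart}
If $C$ is large enough, $\bar x$ lies in a smooth $G$-stable open subset $U_*\subset U$ of the following kind. In type III it is the torus of a toric model. In type II it is a $\G_m$-torsor over the elliptic curve, and $G$ does not exchange its two ends.
\end{lemma}

\begin{proof}
We first find either a $G$-stable torus, or a $G$-invariant ruling with two boundary sections on a blow-down $V_1$ of $V$. In type II we take $V_1=V$ with its ruling.

In type III, let $\overline U$ be the closure of $U$ with its corners minimally resolved. It has rational double points and anticanonical boundary. Run the $G$-equivariant minimal model program for its canonical divisor. This ends with a surface $\overline U_1$ with rational double points that is a del Pezzo surface or has an invariant conic fibration. Let $V_1$ be its minimal resolution. Every contracted curve meets the boundary, so $V\to V_1$ is a composition of blow-ups at boundary points. Hence $V_1^\circ\subset V^\circ$ is $G$-stable, and its complement lies in exceptional chains. In particular $\tilde x\in V_1^\circ$. The preimage of an exceptional chain of $V_1$ is again an exceptional chain, so $\tilde x$ avoids these as well.

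Suppose that $\overline U_1$ is a del Pezzo surface. Then $\Pic(V_1)$ has rank at most $9$, and each boundary component $D$ satisfies $0\le -K\cdot D\le9$ and $D^2\ge-2$. This leaves finitely many possibilities for the sublattice that they span. So for large $C$ the geometric Picard group of $V_1^\circ$ has no $\ell$-torsion. Since $\chi$ is nonconstant, $V_1^\circ$ has a nonconstant unit. In a toric model, the units modulo constants are the characters that have order zero along every boundary component meeting a contracted chain. If they form a lattice of rank $2$, then $V_1^\circ$ is a torus and we are done. If the rank is $1$, a generator defines the required ruling on a corner blow-up of $V_1$.

Suppose that $\overline U_1$ has a conic fibration. We must exclude that the horizontal part of the boundary is an irreducible bisection. In that case the local monodromies of $\chi$ at the two punctures of a general fiber would be both equal and opposite, hence trivial. So $\chi$ would come from the base. It could ramify only under fibers containing a boundary component, and there is at most one such fiber because the rest of the cycle is connected. This would make $\chi$ constant.

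We now have a ruling with boundary sections $S_\pm$. In each case the curves in $V_1^\circ$ that are contracted in $U$ are vertical. In type II let $P$ be the base. In type III, blow up any corners at which $S_+$ meets $S_-$; the vertical boundary then lies over two points, and we let $P\simeq\G_m$ be their complement. Over these two points, the fiber components outside the boundary form exceptional chains, and we discard them.

A singular fiber over $P$ is a chain from $S_+$ to $S_-$, with $(-1)$-curves at the ends and $(-2)$-curves in between. It is a union of two exceptional chains, so it does not contain $\tilde x$. If there is such a fiber, or if we are in type II, then $\chi$ is unramified along $S_\pm$, and $G$ fixes $S_+$ by Lemma~\ref{lem:swap}. Take the part of $V_1^\circ$ over $P$, and delete from each singular fiber the components that do not meet $S_+$. What remains is a $G$-stable $\G_m$-torsor over $P$ containing $\tilde x$. It meets no curve contracted in $U$, so it is an open subset of $U$.
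\end{proof}

\begin{lemma}\label{lem:inertia}
The inertia subgroup of $G$ acts trivially on $U_*$.
\end{lemma}

\begin{proof}
An element $g$ of inertia is an $\F'$-automorphism fixing $\bar x$ and $\chi$.

In type III, take $\bar x$ as the origin of the torus. Then $g$ is an element of finite order in $\mathrm{GL}_2(\Z)$ that fixes a nonzero vector modulo $\ell$. As $0\le\det(1-g)\le4$, it is the identity or a reflection. Suppose that it is a reflection, and let $u$ be a primitive invariant character. Geometrically, $\chi$ is a multiple of a Kummer character of $u$. So it is unramified along the two boundary sections of the ruling defined by $u$. These are exchanged by $g$, contradicting Lemma~\ref{lem:swap}.

In type II, $g$ acts on the elliptic curve with a fixed point. If this action were nontrivial, $1-g$ would be an isogeny of degree at most $4$, and $g$ could not fix $\chi$. So $g$ acts on the torsor by a scalar. This scalar is $1$ because $\bar x$ is fixed.
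\end{proof}

\subsection{Proof of Theorem~\ref{thm:large}}

Remove $W\setminus U_*$ from $\cW$ and take the quotient by $G$. Inertia is tame and acts trivially on the special fiber, so it admits invariant \'etale coordinates. The quotient is therefore a smooth $\cO$-scheme. Its generic fiber is $X$, and its special fiber $U_0$ is an $\F$-form of $U_*$ containing $\bar x$. Every point of $U_0(\F)$ lifts to $X(F)$.

Each $\gamma\in\Br(X)$ has a residue $\chi_\gamma\in\rH^1(U_0)$, tamely ramified at infinity, such that $\gamma(x')=\chi_\gamma(\bar x')$ whenever $x'$ specializes to $\bar x'\in U_0$. For classes of order prime to $p$ this is standard. For $p$-primary classes it descends from $F'$, since $p\nmid\#G$. Let $\Xi$ be the group of these residues modulo constants. We claim that the map
\[
 \lambda\colon U_0(\F)\to\operatorname{Hom}(\Xi,\Q/\Z),\qquad \lambda(y)(\xi)=\xi(y)-\xi(\bar x),
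\]
is surjective.

If $A$ is a torus or an elliptic curve over $\F$, Lang's theorem identifies the tame characters of $A$ modulo constants with the dual of $A(\F)$, by evaluation \cite[Chapter~VI]{Ser59}. This proves the claim in type III. In type II, $U_0$ is fibered over an elliptic curve $E_0$. Let $\Xi_0\subset\Xi$ consist of the characters that come from $E_0$. Given a functional on $\Xi$, first choose a point of $E_0(\F)$ that realizes it on $\Xi_0$. The fiber over this point is a one-dimensional torus, and $\Xi/\Xi_0$ embeds in its group of tame characters modulo constants. So a suitable point of the fiber realizes the functional on all of $\Xi$. This proves the claim.

If $\gamma\in\Br(X)_{>N}$ is normalized and $\chi_\gamma$ is constant, then $\gamma(x)=0$ by Theorem~\ref{thm:residues}(a). Hence the rule $\chi_\gamma\mapsto-\gamma(x)$, for normalized $\gamma$, defines a functional on $\Xi_{>N}$. Extend it by zero on $\Xi_{\le N}$, write it as $\lambda(y)$, and lift $y$ to $x'\in X(F)$. This point satisfies \eqref{eq:goal}. \qed

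\section{Small Residue Fields}

In this section we prove the second case of Theorem~\ref{thm:local}. The argument uses no model of $X$ and makes no assumption on $p$.

\begin{theorem}\label{thm:small}
There is a constant $C=C(d)$ such that the following holds. If $X/F$ has degree $2d$ and $\ell>q^C$ is prime, then $24\,\alpha(x)=\alpha(c_2(X))$ for every $x\in X(F)$ and every $\alpha\in\Br(X)$ of $\ell$-power order.
\end{theorem}

\begin{proof}
We may replace $F$ by extensions of bounded degree, at the cost of enlarging $C$. The bundle $\Omega^1_X(6H)$ is globally generated, and $c_2(X)=c_2(\Omega^1_X(6H))-(6H)^2$. So $c_2(X)$ is a difference of effective cycles of bounded degree, and we may assume that these are supported on rational points. It is then enough to prove that $\alpha(x)=\alpha(y)$ for all $x,y\in X(F)$. We may assume that $\alpha(x)=0$. Choose a smooth curve $\Sigma\in|9H|$ through $x$ and $y$, with Jacobian $J$, and put
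\[
 T=\rH^2(X_{\overline F},\Z_\ell(1)),\qquad Q=\rH^1(\Sigma_{\overline F},\Z_\ell).
\]

\emph{Step 1: eigenvalues.}
The Kuga--Satake abelian scheme exists over a finite \'etale cover of the moduli stack of polarized K3 surfaces \cite{Del72,MP15}. So after a bounded extension there is an abelian variety $A/F$ of bounded dimension such that, for every $\ell$, the representation $T\otimes\Q_\ell$ embeds in $\Q_\ell\oplus\operatorname{End}(V_\ell A)$. After a further bounded extension $A$ and $J$ are semistable. Inertia $I$ then acts unipotently on $T$ and $Q$.

Let $\phi$ be a lift of arithmetic Frobenius that fixes a compatible system of $\ell$-power roots of $\pi$. It acts semisimply on $T\otimes\Q_\ell$ and $Q\otimes\Q_\ell$. For each eigenvalue $\lambda$, the number $q\lambda$ is an algebraic integer of bounded degree. All complex absolute values of $\lambda$ are at most $q$ on $T$, and at most $1$ on $Q$. Taking norms, we see that for large $C$ an eigenvalue congruent to $1$ or $q$ modulo a prime above $\ell$ is equal to $1$ or $q$, respectively.

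It follows that the eigenspaces $T_1$, $T_q$ and $Q_1$ are direct summands, and that $\phi-1$ or $\phi-q$, as appropriate, is invertible on their complements. The monodromy operator multiplies eigenvalues by $q$. Hence inertia acts trivially on $T_q$ and on $Q_1$. In particular $\rH^0(F,Q\otimes\Q_\ell/\Z_\ell)=Q_1\otimes\Q_\ell/\Z_\ell$ is divisible, so $\rH^1(F,Q)$ is torsion free.

\emph{Step 2: the torsion of $\rH^1(F,T)$.}
Consider the exact sequence
\[
 0\to\rH^1(\F,T^I)\to\rH^1(F,T)\to T_I(-1)^{\phi=1}\to0 .
\]
The last group is the image of $T_q(-1)$, on which Galois acts trivially. So every class in the middle has the form $a+(\pi)\cup\kappa$, with $a$ unramified and $\kappa\in T_q(-1)$. Restriction to the closed subgroup generated by $\phi$ kills $(\pi)$, and it embeds $\rH^1(\F,T^I)=T^I\cap T_1$ in the torsion-free group $T_1$. Hence every torsion class has $a=0$.

\emph{Step 3: restriction to the curve.}
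Write $\widetilde\rH$ for the kernel of restriction to $x$. As $X_{\overline F}$ has no odd cohomology,
\[
 \widetilde\rH^2(X,\Z_\ell)=\rH^0(F,T(-1)),\qquad\widetilde\rH^3(X,\Z_\ell(1))=\rH^1(F,T).
\]
By Step 2, the Bockstein of $\alpha$ in $\rH^3(X,\Z_\ell(1))$ equals $(\pi)\cup\kappa$ for some $\kappa\in\widetilde\rH^2(X,\Z_\ell)$.

By a theorem of Berkovich \cite{Ber00}, the Galois invariants of $\rH^2(X_{\overline F},\Q_\ell)$ come from the cohomology of the topological space underlying $X^{\mathrm{an}}$. The space underlying $\Sigma^{\mathrm{an}}$ has the homotopy type of a graph, so $\kappa|_\Sigma$ is torsion. But $\widetilde\rH^2(\Sigma,\Z_\ell)=\rH^1(F,Q)$ is torsion free, so $\kappa|_\Sigma=0$.

Thus $\alpha|_\Sigma$ has trivial Bockstein, which means that it is divisible by every power of $\ell$ in the $\ell$-primary part of $\Br(\Sigma)$. The group $J(F)$ has a pro-$p$ subgroup of finite index, so it has no nonzero divisible character of $\ell$-power order. Therefore $\alpha$ vanishes on $x-y$.
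\end{proof}

\section{Application to the Brauer--Manin Obstruction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ be as in Theorem~\ref{thm:local}, and put $c=C^C$. Let $v$ be a finite place of $k$ above $p$, with ramification index $e$ and residue degree $f$. If $p>Ce$, then hypothesis (1) of Theorem~\ref{thm:local} holds for $k_v$. Otherwise
\[
 q=p^f\le(Ce)^f\le C^{ef}\le C^{[k:\Q]},
\]
and hypothesis (2) holds.

Let $(x_v)$ be an adelic point orthogonal to $B_{\le N}$. At each finite place choose $x'_v$ as in Theorem~\ref{thm:local}, and at the infinite places put $x'_v=x_v$. Since $X$ is proper, $(x_v')$ is an adelic point, and it is still orthogonal to $B_{\le N}$. A class $\alpha\in B_{>N}$ has order prime to $6$, so its invariants at the infinite places vanish. By \eqref{eq:goal} and the reciprocity law for $\alpha(c_2(X))\in\Br(k)$,
\[
 24\sum\nolimits_v\operatorname{inv}_v\alpha(x_v')=\sum\nolimits_v\operatorname{inv}_v\alpha(c_2(X))=0 .
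\]
Hence $(x'_v)$ is orthogonal to $\alpha$, and so to all of $B$. The converse implication is clear.
\end{proof}

\begin{remark}
The proof uses only the local degrees $[k_v:\Q_p]$. So a single $N$ serves for all number fields whose local degrees are at most a given integer, whatever their degrees over $\Q$.
\end{remark}

\appendix

\section{Logarithmic Differentials on Kulikov Surfaces}\label{app}

In this appendix we prove three facts about the special fiber $Y$ of a split Kulikov model. For the first two, assume that $Y$ has type III and that a toric model is given for every component $V$. Let $Z_V$ be its contracted locus, let $Z=\bigcup Z_V$, and let $M_V$ be the character lattice of the torus $V^\circ\setminus Z_V$.

For a triple point $y$, let $M_y$ be the group of divisors supported on the three components through $y$, modulo the divisor of $\pi$. If $y\in V$, orders of vanishing identify $M_V$ with $M_y$. These identifications define a local system $M$ on the dual sphere punctured at the midpoints of the edges. It is the lattice of integral covectors for the usual affine structure with singularities \cite{KS06,GHK15}.

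We recall the computation of its monodromy. Let $D\subset V\cap V'$ be a double curve, and let $\nu(D)$ be the number of contracted curves in the chains that meet $D$, on both sides. Then $\sum\nu(D)=24$. Choose bases $u,w$ of $M_V$ and $u',w'$ of $M_{V'}$ such that $w$ and $w'$ have order one along $D$, and $u$ and $u'$ restrict to the same coordinate on $D$ up to a scalar. The function $ww'/\pi$ restricts to a rational function $h(u)$ on $D$. Away from the two corners, it has no poles and exactly $\nu(D)$ zeros, all in $Z$. In $\Omega|_D$ we get
\begin{equation}\label{eq:glue}
 \dlog u'=\dlog u,\qquad\dlog w+\dlog w'=\varphi_D\dlog u,\qquad\text{where }\varphi_D=u\,h'(u)/h(u).
\end{equation}
Likewise $w+w'=au$ in $M_y$ at the corner $u=0$, where $a$ is the order of $h$ at $0$, and $w+w'=(a+\nu(D))u$ at the corner $u=\infty$. So, for a suitable orientation, the monodromy around every puncture is conjugate in $\mathrm{SL}_2(\Z)$ to $\left(\begin{smallmatrix}1&\nu(D)\\0&1\end{smallmatrix}\right)$.

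The next lemma is a weak form of a theorem of Moishezon and Livn\'e on the monodromy of genus one fibrations \cite{Moi77}. It has a short direct proof.

\begin{lemma}\label{lem:monodromy}
If $\ell\ge11$ and $A$ is an $\ell$-primary torsion group, then $M\otimes A$ has no nonzero global section.
\end{lemma}

\begin{proof}
Passing to a multiple killed by $\ell$, we reduce to $A=\Z/\ell$. Fill in the punctures with $\nu(D)=0$. The oriented complex structures on $M\otimes\mathbb R$ form a bundle with contractible fibers. So there is a continuous family of them, which we may take to have period $\frac{\nu(D)}{2\pi i}\log z$ near each remaining puncture, where the local coordinates $z$ all induce the same orientation. The $j$-invariant of the resulting family of elliptic curves is a continuous map $S^2\to X(1)$. Counting preimages of the cusp shows that its degree is $\pm24$. A nonzero section of $M/\ell$ would lift this map to $X_1(\ell)$. But $X_1(\ell)\to X(1)$ has degree $(\ell^2-1)/2>24$.
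\end{proof}

\begin{lemma}\label{lem:c2}
For $n$ prime to $p$, the class $c_2(\Omega)$ vanishes in $\rH^4(Y\setminus Z,\mu_n^{\otimes2})$.
\end{lemma}

\begin{proof}
The cohomology of $Y\setminus Z$ is that of the semi-simplicial scheme $Y_\bullet$ formed by the surfaces $V\setminus Z$, the curves $D\setminus Z$ and the triple points. Let $A_\bullet$ be the semi-simplicial scheme with one point for each component, one affine line for each double curve, and one point for each triple point $y$, attached to the lines at the values $\varphi_D(y)$. The functions $\varphi_D$ are regular on $D\setminus Z$, so they define a morphism $Y_\bullet\to A_\bullet$.

On $V\setminus Z$ we have $\Omega=M_V\otimes\cO$. By \eqref{eq:glue}, the transition matrices are polynomials in the $\varphi_D$. Hence $\Omega$ is pulled back from a vector bundle on $A_\bullet$, and so are its Chern classes \cite{Gil81}. The terms of $A_\bullet$ lie in simplicial degrees at most $2$ and have no cohomology above degree $1$. Therefore $\rH^4(A_\bullet,\mu_n^{\otimes2})=0$.
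\end{proof}

The first assertion of the last lemma is a logarithmic form of the theorem of Rudakov and Shafarevich; compare \cite{Nak00}.

\begin{lemma}\label{lem:forms}
Let $p\ge11$, and let $Y$ be the special fiber of a split Kulikov model of any type. Then $\rH^0(Y,\Omega)=0$. Moreover, on some component of $Y$ every logarithmic $1$-form is closed.
\end{lemma}

\begin{proof}
In type I there are no nonzero $1$-forms \cite{RS76}.

In type II, the curve $E_1$ meets some curve on $V_0$ with degree $1$, $2$ or $3$. So its class in $\rH^1(V_0,\Omega^1_{V_0})$ is nonzero, and the residue sequence shows that $V_0$ has no nonzero logarithmic $1$-form. The same holds for $V_r$. On a middle component, $\Omega$ is trivial on the general fiber, so a section that vanishes along $E_i$ vanishes on $V_i$. By induction every global section is zero.

In type III, both assertions may be checked after the base change of \ref{pg:bc}, so we may assume that toric models are given. A logarithmic form on $V$ is a logarithmic form on the toric model away from finitely many points. So it lies in $M_V\otimes\F$, and it is closed. A global section of $\Omega$ on $Y$ thus gives a global section of $M\otimes\F$, which is zero by Lemma~\ref{lem:monodromy}.
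\end{proof}

\end{document}
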